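\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\EE}{\mathbb E}
\newcommand{\II}{{\rm i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Fluctuations of the trapped Calogero gas.\\[1mm] Ground state, spectrum and universality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
We study the limit $N\to\infty$ of the quantum Calogero gas
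$$-\sum_i\partial_i^2+\sum_{i\ne j}\frac{g(g-1)}{(x_i-x_j)^2}+g^2N^2\sum_iW(x_i),\qquad g=\beta/2,$$
for every $\beta>0$, in a general smooth single-well trap $W$. We prove that in an explicit coordinate the ground state is a $\beta$-ensemble, up to $O(1/N)$ in total variation. Its local statistics are Sine$_\beta$ in the bulk and Tracy--Widom$_\beta$ at the edge. The low-lying spectrum and the space-time density fluctuations are those of a free boson in a curved metric, as predicted by inhomogeneous Luttinger liquid theory. The results extend to an additional mean-field interaction, and thus also cover trapped interacting fermions. The coordinate is the one that straightens the characteristics of the complex Burgers equation of log-gas dynamics.
\end{quote}

\noindent{\bf Keywords:} Calogero gas, beta-ensembles, Luttinger liquid, complex Burgers equation, excitation spectrum, Tracy--Widom law

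\smallskip
\noindent{\bf Mathematics Subject Classification (2020):} 60B20; 60F05; 81Q10; 81V70; 82B10

\tableofcontents

\section{Introduction and statement of main results}

\subsection{Introduction}

Fix $\beta>0$, put $g:=\beta/2$, and let $N\ge1$. The object of this article is the Hamiltonian
\begin{equation}\label{H}
H=-\sum_i\partial_i^2+\sum_{i\ne j}\frac{g(g-1)}{(x_i-x_j)^2}+\mathcal V,\qquad
\mathcal V:=g^2N^2\sum_iW(x_i)+g^2N\sum_{i,j}U(x_i,x_j),
\end{equation}
acting on symmetric functions in $L^2(\R^N)$. Here $W$ is a trap, and $U$ is a mean-field interaction which may be taken to be $0$ on a first reading. With $\Delta:=\prod_{i<j}(x_j-x_i)$, the operator is defined by closing the form
\begin{equation}\label{form}
\la\Psi,H\Psi\ra=\int\big(|\nabla F|^2+\mathcal V|F|^2\big)|\Delta|^\beta dx,\qquad \Psi=|\Delta|^gF,\quad F\in C_c^\infty(\R^N)\text{ symmetric}.
\end{equation}
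For $\beta=2$, multiplication by ${\rm sgn}\,\Delta$ turns (\ref{H}) into the Hamiltonian of spinless fermions in the mean-field scaling with $\hbar=1/N$. For $\beta\neq2$ the inverse-square term is as strong as the kinetic energy at every scale.

\medskip\noindent We first recall what is known. When $W$ is harmonic and $U=0$, Calogero \cite{Cal} and Sutherland \cite{Sut} solved the model. The spectrum is equally spaced, and the squared ground state is the Gaussian $\beta$-ensemble. Its local limits are Sine$_\beta$ in the bulk \cite{VV} and Airy$_\beta$ at the edge \cite{RRV}. A short list of other traps leads to random matrix ensembles \cite{SLMS}. For a generic trap no formula for the ground state is available, and the physics literature makes two predictions.
\begin{itemize}
\item[(i)] At low energy a trapped gas is a free massless boson, in a curved metric determined by the density profile. See Dubail, St\'ephan, Viti and Calabrese \cite{DSVC} for free fermions, and Brun and Dubail \cite{BD} for interacting gases.
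\item[(ii)] Local statistics do not depend on the trap. In particular the inverse-square interaction, which is marginal at the edge, should give the Tracy--Widom law of index $\beta$. See St\'ephan \cite{Ste} and \cite{SLMS}.
\end{itemize}
For {\em free} fermions ($\beta=2$, $U=0$), Deleporte and Lambert proved local universality \cite{DL1} and Gaussian fluctuations \cite{DL2}. They use the determinantal structure, which disappears with any interaction. Exact transport equations for the Calogero gas were recently found without a trap \cite{BE} and in a harmonic trap \cite{Sar}. The rigorous Bogoliubov-type theories closest to our problem concern trapped mean-field bosons \cite{GS} and homogeneous mean-field fermions \cite{BNPSS}. To our knowledge, neither (i) nor (ii) has been proved for an interacting gas of the form (\ref{H}) in a generic trap. We prove both.

\medskip\noindent The starting point is an idea of Unterberger \cite{Unt} on log-gas dynamics. Near an equilibrium density $\rho$, he reads the linearized complex Burgers equation on the support as a transport equation with velocity proportional to $\II\pi\rho(x)$. He then solves it in the coordinate $\int dx/\rho$. He also notes that this coordinate occurs in \cite{DSVC}, although the equal-time covariances of the two systems differ.

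We use the coordinate to {\em construct} the quantum state. The linearized operator differs from the pure transport operator by a smoothing term. That term disappears if the Vandermonde determinant is written in the cosine of the straightening coordinate. The same substitution solves the many-body Schr\"odinger equation up to an error which is cubic in the fluctuations, hence of order $1$, whereas the gap is of order $N$. All identities we need are derived below.

Other ideas are borrowed as follows. Encoding the zero-point motion of phonons in a two-body factor is a classical heuristic \cite{RC}. Comparison with the Gaussian ensemble by a change of variables is due to Shcherbina \cite{Shc} and to Bekerman, Figalli and Guionnet \cite{BFG}; see \cite{GV} for smooth two-body perturbations. The bound in \S\ref{macro} is a Lieb--Thirring inequality (compare \cite{LS}). Its proof adapts a standard computation of free Fisher information \cite[Ch.~8]{MS}.

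\subsection{Main results}

Let $\rho$ be the probability density minimizing the Thomas--Fermi functional
$$\mathcal E(\rho)=\frac{\pi^2}3\int\rho^3+\int W\rho+\iint U\,\rho\otimes\rho .$$
For some constant $E_F$ it satisfies $\pi^2\rho^2=\max(q,0)$, where $q(x):=E_F-W(x)-2\int U(x,y)\rho(y)dy$.

\medskip\noindent{\bf Assumptions.} {\em
\begin{itemize}
\item[(i)] $W$ is smooth and tends to $+\infty$ at infinity. The kernel $U$ is real, symmetric, positive semi-definite, and bounded together with all its derivatives.
\item[(ii)] (single well) There is an interval $I=[a,b]$ such that $q>0$ on $(a,b)$, $q<0$ outside $I$, and $q'(a)q'(b)\ne0$.
\end{itemize}}

\noindent No convexity of $W$ and no smallness of $U$ is required. When $U=0$, (ii) holds for every confining $W$ with a single critical point. We do not treat several wells. Define
\begin{equation}\label{theta}
\omega:=\pi\Big(\int_a^b\frac{dy}{\pi\rho(y)}\Big)^{-1},\qquad \theta(x):=\omega\int_x^b\frac{dy}{\pi\rho(y)}\in[0,\pi],\qquad \xi:=\cos\theta .
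\end{equation}
On $I$ we expand $f=\sum_{k\ge0}f_k\cos k\theta$ and put $\hat f:=(f_k)_{k\ge1}$. Likewise $\hat U=(U_{kl})_{k,l\ge1}$ is the matrix of cosine coefficients of $U$. On $\ell^2$, let
\begin{equation}
\Lambda:={\rm diag}(1,2,3,\dots),\qquad \Omega:=\big(\Lambda^2+\tfrac1{2\omega}\Lambda\hat U\Lambda\big)^{1/2}.
\end{equation}
The eigenvalues of $\Omega$ satisfy $\Omega_j\ge j$, with equality when $U=0$.

\bigskip\noindent{\bf (A)} The first group of results concerns the {\em ground state} $\Psi_N$. Suppose $U=0$. Then under $\Psi_N^2dx$ the points $\xi(x_1),\dots,\xi(x_N)$ form a one-cut $\beta$-ensemble, up to $O(1/N)$ in total variation. For $U\ne0$ there is an explicit additional two-body factor. We also obtain the ground state energy, which is of order $N^3$, up to $O(1)$. This is Theorem \ref{th:ground}. Prediction (ii) follows (Theorem \ref{th:local}): the bulk statistics are Sine$_\beta$, and
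$$|q'(b)|^{1/3}N^{2/3}\big(\max_ix_i-b\big)\ \overset{law}{\longrightarrow}\ {\rm TW}_\beta .$$

\medskip\noindent{\bf (B)} The second group establishes prediction (i). The {\em excitation energies}, divided by $N$, converge with their multiplicities to the finite sums $\beta\omega\sum_jn_j\Omega_j$, $n_j\in\{0,1,\dots\}$ (Theorem \ref{th:spectrum}). The {\em density fluctuations} converge, in real and in imaginary time, to the corresponding free field (Theorem \ref{th:cov}). For $U=0$ and imaginary time $\tau$, the limiting height function is the Gaussian free field in the coordinate $\theta(x)+\II\beta\omega\tau$.

\section{The trial state}

{\em Notation.} Let $X:=\sum_i\delta_{x_i}$ and $Y:=X-N\rho$; the latter has total mass $0$. Brackets $\la f,Y\ra$ denote integration, and $(RY)(x):=\int R(x,y)Y(dy)$ for a kernel $R$. We put
$$Df(x,y):=\frac{f(x)-f(y)}{x-y},\qquad L(x,y):=\log|x-y|,\qquad \cD(f,h):=\int f'h'\rho,$$
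and $G(z):=\int\rho(y)dy/(z-y)$. Fluctuations and outliers are measured by
$$|Y|_m:=\sup\{\la f,Y\ra:\|f\|_{C^m}\le1\},\qquad \dd_s:=\sum_id(x_i)^s,\qquad d(x):=\min(1,{\rm dist}(x,I)),$$
where $\|f\|_{C^m}=\max_{j\le m}\sup_\R|f^{(j)}|$. For $m,s\ge1$ one has $|Y|_m\le|Y|_1\le2N$ and $\dd_s\le|Y|_1$. Moreover $|Y|_m$ is a Lipschitz function of $x\in\R^N$, with $|\nabla|Y|_m|^2\le N$.

We extend $\cos k\theta$ to a function $e_k\in C_c^\infty(a-1,b+1)$ as in \S\ref{app:norms}, and write $Y_k:=\la e_k,Y\ra$. The subscript in $C_b^m$ means that the function and its derivatives are bounded. Constants $c,C>0$ never depend on $N$, which is assumed large.

\subsection{An example: the harmonic trap}

For $W=4x^2$ and $U=0$ the squared ground state is the Gaussian ensemble
$$d\GG\propto|\Delta(y)|^\beta e^{-\beta N\sum y_i^2}dy,$$
with limit density $\rho_{sc}=\frac2\pi\sqrt{1-y^2}$. The operator
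$$\sum_i\partial_i^2+\beta\sum_{i<j}\frac{\partial_i-\partial_j}{y_i-y_j}-2\beta N\sum_iy_i\partial_i$$
is symmetric in $L^2(\GG)$. It multiplies a symmetric polynomial of degree $n$ by $-2\beta Nn$, up to terms of lower degree. Since polynomials are dense, the symmetric subspace has an orthogonal basis of polynomial eigenfunctions, and their gradients are orthogonal too. Let $p_nf$ be the projection of $f$ onto symmetric polynomials of degree $\le n$. Bessel's inequality gives
\begin{equation}\label{bessel}
\|f-p_nf\|^2_{L^2(\GG)}\le\frac1{2\beta Nn}\int|\nabla f|^2d\GG
\end{equation}
for every symmetric Lipschitz $f$ with compact support.

\subsection{Characteristics and the linearized equation}

Near $b$ the function $\theta^2$ is smooth with a simple zero, and so is $(\pi-\theta)^2$ near $a$. Hence $\xi:I\to[-1,1]$ is a smooth increasing diffeomorphism. We extend it to a diffeomorphism of $\R$ equal to the identity outside a compact set.

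The image $\nu$ of $\rho$ under $\xi$ has density $\sqrt{1-s^2}$ times a smooth positive function. By (\ref{cheb}), $L\nu$ is smooth on $[-1,1]$. By the same formula, just outside this interval any smooth extension of it exceeds $L\nu$ by an amount of order ${\rm dist}^{3/2}$. We may therefore fix a smooth $\tilde V$ with
$$\tilde V=L\nu\ \text{ on }[-1,1],\qquad \tilde V>L\nu\ \text{ elsewhere},\qquad \tilde V(s)=s^2\ \text{ for large }|s|.$$
Then $|\Delta(s)|^\beta e^{-\beta N\sum\tilde V(s_i)}ds$ is a regular one-cut $\beta$-ensemble with equilibrium measure $\nu$. Let $\PP_N$ be the law of the points $x_i=\xi^{-1}(s_i)$. Put $K_0:=\log D\xi\in C_b^\infty(\R^2)$ and $V:=\tilde V\circ\xi-K_0\rho$. Changing variables gives
\begin{equation}\label{P}
d\PP_N\propto|\Delta|^\beta\exp\Big(g\la K_0,Y^{\otimes2}\ra-\beta N\la V,Y\ra+(1-g)\la\log\xi',Y\ra\Big)dx,\qquad V=L\rho\ \text{ on }I.
\end{equation}

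The matrix $\Sigma:=\Omega-\Lambda$ is positive semi-definite and rapidly decreasing (Lemma \ref{lem:root}). Set
$$J:=2\sum_{k,l\ge1}\frac{\Sigma_{kl}}{kl}\,e_k\otimes e_l,\qquad K:=K_0-J .$$
The linearized log-gas dynamics acts on test functions through $\cA h:=V'h'-(Dh')\rho$; this is the operator studied in \cite{Unt}. We introduce a corrected operator and a quadratic form:
\begin{align}
\cB h(y)&:=\cA h(y)-\cD(h,K(\cdot,y)),\\
\mathcal Q(Y)&:=\la DV'+U,Y^{\otimes2}\ra+2\la\cA(KY),Y\ra-\cD(KY,KY).
\end{align}

\begin{Lemma}\label{lem:char}
The following statements hold for $V$, and for any $C^2$ function equal to $V$ on $I$.
\begin{itemize}
\item[(i)] (stationary Burgers equation) On $\R$, $\ 2(DV')\rho-V'^2=-(V'-G(\cdot+\II0))^2$. On $I$ this equals $q$.
\item[(ii)] (transport) $\widehat{\cB h}=\omega\Lambda^{-1}\Omega\Lambda\hat h$ for smooth $h$. In particular $\cB=\omega|\partial_\theta|$ modulo constants when $U=0$.
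\item[(iii)] $\mathcal Q(\sigma)=0$ for every $\sigma\in C_c^\infty(a,b)$ with $\int\sigma=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Apply (\ref{sym}) to $f=1/(z-\cdot)$. This gives $G(z)^2=2\int\frac{V'(y)\rho(y)}{z-y}dy$, so that
$$\int\frac{V'(x)-V'(y)}{z-y}\rho(y)dy=V'(x)G(z)-\tfrac12G(z)^2 .$$
Let $z\to x+\II0$. On $I$ one has $G(x+\II0)=V'-\II\pi\rho$.

(ii) Let $\sigma$ be as in (iii). Put $\sigma_k:=\int e_k\sigma$, $\vec\sigma:=(\sigma_k)_{k\ge1}$ and $M:=\Lambda^{-1}\Omega\Lambda^{-1}=\Lambda^{-1}+\Lambda^{-1}\Sigma\Lambda^{-1}$. The defining property of $\theta$ is that $\rho|\theta'|=\omega/\pi$ is constant. It yields both
\begin{equation}\label{diag}
\cD(e_k,e_l)=\frac\omega2k^2\delta_{kl}\qquad\text{and}\qquad \pi^2\int\rho\sigma^2=2\omega|\vec\sigma|^2 .
\end{equation}
By (\ref{logcos}), $(L+K)\sigma=-2\sum_k(M\vec\sigma)_ke_k$ on $I$. By (\ref{sym}), $\la\cA h,\sigma\ra=-\cD(h,L\sigma)$. Therefore
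$$\la\cB h,\sigma\ra=-\cD(h,(L+K)\sigma)=\omega\,(M\Lambda^2\hat h)\cdot\vec\sigma ,$$
which determines $\cB h$ on $I$ up to a constant.

(iii) Take the coefficient of $t^2$ in (\ref{cubic}) for the density $\rho+t\sigma$, and use (\ref{sym}):
$$\la DV',\sigma^{\otimes2}\ra+\cD(L\sigma,L\sigma)=\pi^2\int\rho\sigma^2 .$$
Completing the square, we get
\begin{align*}
\mathcal Q(\sigma)&=\pi^2\int\rho\sigma^2+\la U,\sigma^{\otimes2}\ra-\cD\big((L+K)\sigma,(L+K)\sigma\big)\\
&=\vec\sigma\cdot\big(2\omega+\hat U-2\omega M\Lambda^2M\big)\vec\sigma .
\end{align*}
This vanishes because $M\Lambda^2M=\Lambda^{-1}\Omega^2\Lambda^{-1}=1+\hat U/2\omega$.
\end{proof}

Define $\cB^{-1}f:=\omega^{-1}\sum_k(\Lambda^{-1}\Omega^{-1}\Lambda\hat f)_ke_k$. By Lemma \ref{lem:root} this is a continuous map $C^\infty(I)\to C_c^\infty(\R)$, and $\cB\cB^{-1}f-f$ is constant on $I$. Let
$$k_2(y):=\int\partial_x^2K(x,y)\rho(x)dx,\qquad u:=\tfrac{1-g}2\,\cB^{-1}(k_2-V'').$$
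The {\em trial state} is the normalized function
\begin{equation}\label{trial}
\Psi_N^*\propto|\Delta|^ge^{S},\qquad S:=\frac g2\la K,Y^{\otimes2}\ra-gN\la V,Y\ra+\la u,Y\ra .
\end{equation}
Write $d\QQ_N:=(\Psi_N^*)^2dx$ and $u_0:=2u-(1-g)\log\xi'\in C_c^\infty$. By (\ref{P}),
\begin{equation}\label{Q}
d\QQ_N\propto\exp\big(-g\la J,Y^{\otimes2}\ra+\la u_0,Y\ra\big)\,d\PP_N .
\end{equation}
If $U=0$ then $J=0$. In that case the image of $\QQ_N$ under $\xi$ is exactly the $\beta$-ensemble with potential $\tilde V-\frac1{\beta N}u_0\circ\xi^{-1}$.

\subsection{The local energy}

For a $C^1$ vector field ${\bf v}$ on $\R^N$ commuting with permutations, let
$${\rm div}_\beta{\bf v}:=\sum_i\partial_i{\bf v}_i+g\sum_{i\ne j}\frac{{\bf v}_i-{\bf v}_j}{x_i-x_j},\qquad E[{\bf v}]:=\mathcal V-|{\bf v}|^2-{\rm div}_\beta{\bf v}.$$
Since $|\Delta|^\beta\in W^{1,1}_{loc}$, we may integrate by parts. For $\Psi=|\Delta|^gF$, with $F$ symmetric, Lipschitz and compactly supported, this gives
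\begin{equation}\label{barta}
\la\Psi,H\Psi\ra=\int|\nabla F-F{\bf v}|^2|\Delta|^\beta dx+\int E[{\bf v}]\,|\Psi|^2dx .
\end{equation}
Let $\cL:={\rm div}_\beta\nabla+2\nabla S\cdot\nabla$. For symmetric $f\in C_c^\infty$ we also have
\begin{equation}\label{gst}
H(f\Psi_N^*)=\big(E[\nabla S]f-\cL f\big)\Psi_N^* .
\end{equation}
Put $\kappa(x):=\partial_1\partial_2K(x,x)$ and
\begin{equation}\label{Estar}
E_*:=g^2N^3\mathcal E(\rho)+g(1-g)N^2\int V''\rho-N\int\big(g\kappa+u'^2+(1-g)u''\big)\rho .
\end{equation}

\begin{Lemma}\label{lem:loc}
Let $s,m\ge1$. Modify $V$ outside $I$ in any way such that $V'\in C_b^{s+2}$, and define $S$ and $\cL$ with this $V$. Let $r:=-q-(V'-G(\cdot+\II0))^2$, which vanishes on $I$.
\begin{itemize}
\item[(i)] $\big|E[\nabla S]-E_*-g^2N^2\la r,X\ra\big|\le CN(1+|Y|_1)\dd_s+C_m(1+|Y|_m)^3$.
\item[(ii)] Let $f\in C_b^\infty$, $h=\cB^{-1}f$, and ${\sf m}(f):=\beta^{-1}\int(2u'h'+(1-g)h'')\rho$. For some $m'=m'(m,s)$,
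$$\big|\cL\la h,Y\ra+\beta N\big(\la f,Y\ra-{\sf m}(f)\big)\big|\le C_m\|f\|_{C^{m'}}\big(N\dd_s+(1+|Y|_m)^2\big).$$
\end{itemize}
\end{Lemma}

\begin{proof}
(i) We have $\partial_iS=v(x_i)$, where $v=-gNV'+\phi'$ and $\phi=gKY+u$. Hence
$$E[\nabla S]=\mathcal V-\la v^2,X\ra-g\la Dv,X^{\otimes2}\ra-(1-g)\la v',X\ra-g\la\kappa,X\ra .$$
By the definition of $q$,
\begin{equation}\label{pot}
\mathcal V=g^2N^3\Big(\mathcal E(\rho)+\frac{2\pi^2}3\int\rho^3\Big)-g^2N^2\la q,X\ra+g^2N\la U,Y^{\otimes2}\ra .
\end{equation}
Substitute $X=N\rho+Y$. By (\ref{sym}), for every smooth $h$,
\begin{equation}\label{loop}
2N\la V'h',X\ra-\la Dh',X^{\otimes2}\ra=2N\la\cA h,Y\ra-\la Dh',Y^{\otimes2}\ra .
\end{equation}
By (\ref{sym}) and (\ref{cubic}),
$$\la DV',X^{\otimes2}\ra=-\frac{2\pi^2}3N^2\int\rho^3+2N\la(DV')\rho,X\ra+\la DV',Y^{\otimes2}\ra .$$
Use (\ref{loop}) with $h=\phi$, and Lemma \ref{lem:char}(i). We obtain the exact formula
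\begin{align}
E[\nabla S]={}&E_*+g^2N^2\la r,X\ra+g^2N\mathcal Q(Y)+gN\la2\cB u+(1-g)(V''-k_2),Y\ra\nonumber\\
&-g\la D\phi',Y^{\otimes2}\ra-\la\phi'^2+(1-g)\phi''+g\kappa,Y\ra .\label{exact}
\end{align}
The second line is a polynomial of degree $3$ in $Y$, with fixed $C_b^\infty$ kernels. It is therefore bounded by $C_m(1+|Y|_m)^3$.

By the choice of $u$, the test function in the last term of the first line is constant on $I$. The form $\mathcal Q$ has a symmetric kernel in $C_b^{s+1}$. By Lemma \ref{lem:char}(iii), this kernel equals $\varphi(x)+\varphi(y)$ on $I^2$ for some $\varphi\in C_c^\infty$. Constants and such sums do not contribute, because $Y$ has mass $0$. So Lemma \ref{lem:norms}(i),(ii) bounds these two terms.

(ii) We have $\cL\la h,Y\ra=2\la vh',X\ra+g\la Dh',X^{\otimes2}\ra+(1-g)\la h'',X\ra$. By (\ref{loop}) this equals
$$-\beta N\big(\la\cB h,Y\ra-{\sf m}(f)\big)+g\la Dh',Y^{\otimes2}\ra+\la2\phi'h'+(1-g)h'',Y\ra .$$
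The last two terms have degree $\le2$ in $Y$, and $\cB h-f$ is constant on $I$. We conclude as in (i).
\end{proof}

If all particles lie in $[a-2,b+2]$, only the values of $V$ on this interval matter. The lemma then applies to the unmodified $V$, with any $s$. In this case $r$ is smooth by Lemma \ref{lem:char}(i), and we get
\begin{equation}\label{err}
|E[\nabla S]-E_*|\le C_sN^2\dd_s+C_m(1+|Y|_m)^3\qquad\text{on }[a-2,b+2]^N .
\end{equation}

\section{A priori bounds}

The error (\ref{err}) is small only when $Y$ is small and there are no outliers. We show that every state of low energy has both properties. Throughout the section $p:=300$.

\begin{Proposition}\label{prop:coercive}
There is an integer $m$ such that, as quadratic forms,
$$H-E_*\ge cN|Y|_m^2+cN^2\dd_{p+1}-CN .$$
\end{Proposition}

Fix smooth functions $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,1]$ and $\chi_1=0$ on $[2,\infty)$. For a symmetric Lipschitz function $\vartheta\geq 0$, the IMS localization formula reads
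\begin{equation}\label{ims}
\la\Psi,H\Psi\ra=\sum_{j=1,2}\Big(\la\chi_j(\vartheta)\Psi,H\chi_j(\vartheta)\Psi\ra-\int|\nabla\chi_j(\vartheta)|^2|\Psi|^2\Big).
\end{equation}
Take $\vartheta=N^{-9/10}|Y|_1$, so that $|\nabla\vartheta|^2\le N^{-4/5}$. It then suffices to prove the Proposition separately for states supported in $\{|Y|_1\ge N^{9/10}\}$ and in $\{|Y|_1\le2N^{9/10}\}$.

\subsection{Large fluctuations}\label{macro}

Let $\mu:=X/N$ and $\eta:=N^{-1/3}$, and let $P_\eta$ be the Poisson kernel. Write
$$\int\frac{\mu(dy)}{t+\II\eta-y}=A(t)-\II\pi\sigma(t),\qquad \sigma=P_\eta*\mu,\qquad v:=P_\eta*A .$$
For $z=t+\II\eta$ we have $P_\eta(t-x)=-\frac1\pi{\rm Im}\frac1{z-x}$ and $D\frac1{z-\cdot}(x,y)=\frac1{(z-x)(z-y)}$. Hence $\la Dv,\mu^{\otimes2}\ra=2\int A^2\sigma$. Jensen's inequality gives $\la v^2,\mu\ra\le\int A^2\sigma$. By (\ref{cubic}), $\int A^2\sigma=\frac{\pi^2}3\int\sigma^3$.

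Choose ${\bf v}_i:=-gNv(x_i)=-g\sum_j{\rm Re}\,(x_i-x_j+2\II\eta)^{-1}$. The derivatives $\partial_i{\bf v}_i$ and the missing diagonal terms in ${\rm div}_\beta{\bf v}$ contribute $O(N^2\eta^{-2})$. Thus
$$E[{\bf v}]\ge\mathcal V+g^2N^3\frac{\pi^2}3\int\sigma^3-CN^{8/3}.$$
In (\ref{pot}) we drop the nonnegative $U$-term and use $-q\ge-\pi^2\rho^2+c\,d$. Replacing $\mu$ by $\sigma$ against a bounded Lipschitz function, such as $\rho^2$, costs $O(\eta\log N)$. Since $\sigma^3-3\rho^2\sigma+2\rho^3=(\sigma-\rho)^2(\sigma+2\rho)$, we find
$$E[{\bf v}]-E_*\ge cN^3\int\rho(\sigma-\rho)^2+cN^2\dd_1-CN^{8/3}\log N .$$
Both densities have mass $1$, so
$$\|\sigma-\rho\|_{L^1(\R)}^2\le4\|\sigma-\rho\|^2_{L^1(I)}\le4\int_I\frac{dx}\rho\int\rho(\sigma-\rho)^2 .$$
Moreover $|Y|_1\le N\|\sigma-\rho\|_{L^1}+CN\eta\log N$. By (\ref{barta}) we conclude that
$$H-E_*\ge cN|Y|_1^2+cN^2\dd_1-CN^{8/3}\log N .$$
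When $|Y|_1\ge N^{9/10}$, the first term is at least $cN^{14/5}$ and absorbs the last one. This proves the Proposition in the first region.

\subsection{Small fluctuations}

We now work on $\{|Y|_1\le2N^{9/10}\}$.

\medskip\noindent{\bf A. Outliers.} Let $\varphi_0:\R_+\to[0,1]$ be smooth, equal to $t^p$ near $0$, at least $t^p$ on $[0,1]$, and equal to $1$ for $t\ge1$. Put $\varphi:=\varphi_0({\rm dist}(\cdot,I)/\delta)$ with $\delta<1$. In this subsection we replace $V'$ by $(1-\varphi)V'+\varphi G$. This function is in $C_b^{p-2}$, because $|G^{(j)}|\le C_jd^{-j-1}$ outside $I$.

Let $r_0$ be the function $r$ of the unmodified potential. It is smooth and vanishes on $I$, so $|r_0|\le Cd^{p+2}$ near $I$. Outside $I$, the new function is
$$r=\big(1-(1-\varphi)^2\big)|q|+(1-\varphi)^2r_0\ \ge\ \varphi|q|-|r_0|{\bf 1}_{d\le\delta}\ \ge\ c\,d^{p+1},$$
provided $\delta$ is fixed small enough. Lemma \ref{lem:loc}(i) with $s=p-4$ gives, for every $m\ge1$,
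\begin{equation}\label{A1}
E[\nabla S]-E_*\ge cN^2\dd_{p+1}-CN^{19/10}\dd_{p-4}-C_m\big(1+N^{9/10}|Y|_m^2\big).
\end{equation}
Splitting the particles according to whether $d(x_i)\ge N^{-1/100}$, we see that
\begin{equation}\label{A2}
N^{19/10}\dd_{p-4}\le N^{2-1/20}\dd_{p+1}+1 .
\end{equation}

\medskip\noindent{\bf B. One mode at a time.} Let $k\ge1$ and $Z:=\la\cB^{-1}e_k,Y\ra$. By Lemma \ref{lem:loc}(ii) there is $\Gamma=C_mk^{C_m}\ge1$ such that
$$|\cL Z+\beta NY_k|\le\Gamma N\,\Xi,\qquad \Xi:=1+\dd_{p-4}+N^{-1/10}|Y|_m,$$
and $|\nabla Z|^2+|\nabla Y_k\cdot\nabla Z|\le\Gamma N$. With $\lambda:=\beta/(4\Gamma^2)$,
\begin{align*}
E[\nabla S+\lambda Y_k\nabla Z]-E[\nabla S]&=-\lambda Y_k\cL Z-\lambda\nabla Y_k\cdot\nabla Z-\lambda^2Y_k^2|\nabla Z|^2\\
&\ge N\Big(\frac{\beta^2}{8\Gamma^2}Y_k^2-\frac{\Xi^2+\beta}4\Big).
\end{align*}
Note that $N\dd_{p-4}^2\le2N^{19/10}\dd_{p-4}$, so (\ref{A2}) controls this part of $N\Xi^2$.

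Let $\Psi$ be a normalized state supported in our region, and let $\EE$ denote expectation under $|\Psi|^2dx$. Put
$$e:=\la\Psi,(H-E_*)\Psi\ra/N,\qquad a_m:=\EE|Y|_m^2,\qquad o:=N\,\EE\,\dd_{p+1}.$$
By (\ref{barta}), (\ref{A1}) and (\ref{A2}), uniformly in $k$,
$$c_mk^{-2C_m}\,\EE Y_k^2+c\,o\le e+C_m\big(1+N^{-1/10}a_m\big).$$

\medskip\noindent{\bf C. Iteration.} Average the last inequality over $k$, with weights proportional to $k^{-2}$. For $m'$ large, Lemma \ref{lem:norms}(iii) gives $|Y|_{m'}^2\le C\sum_kk^{2-2m'}Y_k^2+CN\dd_{p+1}$. Hence for every $m$ there is $m'$ such that
\begin{equation}\label{iter}
c_m(a_{m'}+o)\le e+C_m\big(1+N^{-1/10}a_m\big).
\end{equation}
Start from $a_1\le4N^2$ and apply (\ref{iter}) twenty times. This yields an $m$ with $a_m\le C(1+\max(e,0))$. One more application gives $e\ge c(a_{m'}+o)-C$. This completes the proof of Proposition \ref{prop:coercive}. \hfill$\Box$

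\section{Spectrum, ground state and fluctuations}

\subsection{General framework}

We quote three results. The first two hold for any regular one-cut $\beta$-ensemble, $\beta>0$, with a smooth potential that is quadratic at infinity. We write $\nu$ for its equilibrium measure.
\begin{itemize}
\item[(F1)] For $f\in C_c^\infty$, $\ \EE\exp\big(\sum f(s_i)-N\int fd\nu\big)$ converges, and so is bounded in $N$. This is the form in which Johansson's central limit theorem \cite{Joh} is proved for smooth potentials in \cite{BLS}.
\item[(F2)] With probability at least $1-e^{-N^c}$, all particles are within $N^{-3/5}$ of the support of $\nu$ \cite[Theorem 2.4]{BEY}.
\item[(F3)] Under $\GG$, for $|y_0|<1$, the points $2\pi N\rho_{sc}(y_0)(y_i-y_0)$ converge in law to the translation-invariant process Sine$_\beta$ \cite{VV}. The $n$ largest of the points $2N^{2/3}(y_i-1)$ converge in law to the $n$ largest points of Airy$_\beta$, whose top point has law ${\rm TW}_\beta$ \cite{RRV}.
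\end{itemize}

Let $\zeta:I\to[-1,1]$ be the increasing map sending $\rho$ to $\rho_{sc}$. It is a smooth diffeomorphism. Indeed, for both densities, the mass between a point and the nearby edge, raised to the power $2/3$, is smooth with a simple zero. Extend $\zeta$ to $\R$ as we did $\xi$, and let $\GG_N$ be the law of $(\zeta^{-1}(y_i))$ under $\GG$.

From now on $m$ is fixed, and large enough for Proposition \ref{prop:coercive} and for the next lemma. Call a functional $\Theta$ on the dual of $C_b^m$ {\em regular} if it is bounded, Lipschitz, and independent of $N$.

\begin{Lemma}\label{lem:prob}
\begin{itemize}
\item[(i)] Under $\QQ_N$ and $\GG_N$, every moment of $|Y|_m$ is bounded. The event $\max d(x_i)>N^{-1/2}$ has probability at most $e^{-N^c}$.
\item[(ii)] If $\Theta$ is regular, there are bounded continuous functions $\Theta_n$ such that, under both laws,
$$\lim_n\limsup_N\|\Theta(Y)-\Theta_n(Y_1,\dots,Y_n)\|_{L^2}=0 .$$
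\item[(iii)] Uniformly on $A_N:=\{\max d(x_i)\le4N^{-1/1000}\}$,
$$d\QQ_N/d\GG_N=(1+o(1))\,c_N\,e^{T(Y)} .$$
Here $c\le c_N\le C$, and $T$ is a fixed quadratic polynomial in $Y$ with $C_b^\infty$ kernels.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Consider first $\PP_N$ and $\GG_N$. The sub-exponential Orlicz norms of $\la f,Y\ra$ are continuous seminorms on the Fr\'echet space of smooth $f$ supported in $[a-1,b+1]$. By (F1) they are bounded in $N$ for each $f$. By the Banach--Steinhaus theorem they are bounded by $C\|f\|_{C^j}$ for some $j$. So $\|Y_k\|_{L^r}\le C_rk^{2j}$ for all $r$. Now use Lemma \ref{lem:norms}(iii) with $s=3$, and (F2).

In (\ref{Q}) the kernel $J$ is positive semi-definite, and the normalizing constant is bounded below by Jensen's inequality. By (F1), $d\QQ_N/d\PP_N$ is then bounded in $L^2(\PP_N)$. All the bounds pass to $\QQ_N$ by Cauchy--Schwarz.

(ii) Evaluate $\Theta$ at the functional $f\mapsto\sum_{k=1}^nf_kY_k$. Its distance to $Y$ is at most $C\sum_{k>n}k^{-m}|Y_k|+C\dd_3$.

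(iii) Formula (\ref{P}) holds for $\GG_N$, with $(\zeta,y^2)$ in place of $(\xi,\tilde V)$. The two functions $V$ differ by a constant on $I$. Their difference thus contributes $O(N\dd_s)$ to the exponent for every $s$, which is $o(1)$ on $A_N$. The bounds on $c_N$ hold because, for large $R$, the event $A_N\cap\{|Y|_m\le R\}$ has probability at least $1/2$ under both laws.
\end{proof}

\subsection{Spectrum and ground state}

Let $E_0\le E_1\le\cdots$ be the min-max values of $H$. Put $\eps_j:=\beta\omega\Omega_j$, and list the finite sums $\sum_jn_j\eps_j$, with multiplicity, as $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$.

\begin{Theorem}[excitation spectrum]\label{th:spectrum}
Under the Assumptions, $(E_j-E_0)/N\to\lambda_j$ for every $j$. If $U=0$, the limiting levels are $\beta\omega n$, and the multiplicity of $\beta\omega n$ is the number of partitions of $n$.
\end{Theorem}

\begin{Theorem}[ground state]\label{th:ground}
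Under the Assumptions, for large $N$ the ground state $\Psi_N$ is unique. With a suitable choice of sign,
$$\|\Psi_N-\Psi_N^*\|_{L^2}\le\frac CN,\qquad \|\Psi_N^2dx-\QQ_N\|_{TV}\le\frac CN,\qquad |E_0-E_*|\le C .$$
\end{Theorem}

\noindent{\bf Remark.} Let $\{\xi,x\}$ be the Schwarzian derivative of $\xi$. In (\ref{Estar}) one has
$$-g\int\kappa\rho=-\frac g6\int\{\xi,x\}\rho+g\omega\,{\rm Tr}(\Omega-\Lambda).$$
The first term is a conformal anomaly, and the second is the shift of the zero-point energy of the phonons. For $W=x^2$ and $U=0$ we get $E_*=g^2N^3+g(1-g)N^2$, which is Calogero's exact value.

\medskip\noindent{\bf Proof of Theorems \ref{th:spectrum} and \ref{th:ground}.} Let $\cH:=(H-E_*)/N$.

\medskip\noindent{\bf A. Approximate eigenfunctions.} Let $(w_j)$ be a real orthonormal eigenbasis of $\Omega$. Set
$$h_j:=\sqrt{2\beta\Omega_j}\sum_k(\Lambda^{-1}w_j)_k\,e_k,\qquad Z_j:=\la h_j,Y\ra-{\sf m}(h_j).$$
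Then $\cB^{-1}h_j=\beta h_j/\eps_j$, and $\cD(h_j,h_l)=\eps_j\delta_{jl}$ by (\ref{diag}). On $[a-2,b+2]^N$, Lemma \ref{lem:loc}(ii) gives
\begin{equation}\label{OU}
\cL Z_j=-N\eps_jZ_j+O\big(N\dd_8+(1+|Y|_m)^2\big),\qquad \nabla Z_j\cdot\nabla Z_l=N\eps_j\delta_{jl}+O(|Y|_m).
\end{equation}

Let $\mathcal F$ be the $L^2$ space of independent standard Gaussian variables $z_1,z_2,\dots$, and let $\cH_\infty:=\sum_j\eps_j(-\partial_{z_j}^2+z_j\partial_{z_j})$. Normalized products of Hermite polynomials form an orthonormal eigenbasis $\Pi_0=1,\Pi_1,\dots$, with eigenvalues $\lambda_0,\lambda_1,\dots$.

Fix $\chi_0\in C_c^\infty(a-2,b+2)$, with values in $[0,1]$ and equal to $1$ on $[a-1,b+1]$. For a polynomial $\Pi$ in finitely many variables, put
$$\iota_N\Pi:=\Pi(Z_1,Z_2,\dots)\,\Psi_N^*\prod_i\chi_0(x_i).$$
We apply (\ref{gst}) and the chain rule, then (\ref{err}) with $s=8$, (\ref{OU}) and Lemma \ref{lem:prob}(i). The terms containing derivatives of $\chi_0$ are polynomially bounded in $N$ and live on an event of probability at most $e^{-N^c}$. We obtain
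\begin{equation}\label{quasi}
\|\cH\,\iota_N\Pi-\iota_N\cH_\infty\Pi\|\le C_\Pi/N .
\end{equation}

Since $\cH$ is symmetric, (\ref{quasi}) implies $\lambda_l\la\iota_N1,\iota_N\Pi_l\ra\to0$. So under $\QQ_N$ the joint moments of $(Z_j)$ converge to those of $(z_j)$. In particular the vectors $\iota_N\Pi_l$ are asymptotically orthonormal.

For $f\in C_b^\infty$, let $\alpha_j(f):=w_j\cdot\Lambda\hat f/\sqrt{2\beta\Omega_j}$. By Lemma \ref{lem:root}, the series $\sum_j\alpha_j(f)h_j$ converges in every $C^r$ norm. Its sum equals $f$ on $I$, up to a constant. By Lemmas \ref{lem:prob}(i) and \ref{lem:norms}(i), it follows that under $\QQ_N$
\begin{equation}\label{clt}
\la f,Y\ra\longrightarrow{\sf Y}(f):={\sf m}(f)+\sum_j\alpha_j(f)z_j ,
\end{equation}
jointly in $f$, in law and with all moments. Consequently, for bounded continuous $\varphi$ and polynomials $\Pi,\Pi'$,
\begin{equation}\label{mult}
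\big\|\varphi(\la f^1,Y\ra,\dots,\la f^n,Y\ra)\,\iota_N\Pi-\iota_N\Pi'\big\|\to\big\|\varphi({\sf Y}(f^1),\dots,{\sf Y}(f^n))\,\Pi-\Pi'\big\|_{\mathcal F}.
\end{equation}

\medskip\noindent{\bf B. Completeness.} {\em We claim that no subsequence of real unit vectors $\Phi_N$ can satisfy both $\la\Phi_N,\cH\Phi_N\ra\le C$ and $\la\Phi_N,\iota_N\Pi\ra\to0$ for all $\Pi$.}

Suppose that there is one. We may take $\Phi_N$ in the core (\ref{form}). Polynomials are dense in $\mathcal F$, so (\ref{mult}) and Lemma \ref{lem:prob}(ii) give
\begin{equation}\label{orth}
\la\Phi_N,\Theta(Y)\Psi_N^*\ra\to0\qquad\text{for every regular }\Theta .
\end{equation}
Let $\vartheta:=\max\big(|Y|_m/R,\ N^{1/1000}\max_id(x_i)\big)$, and define $f$ by $f\Psi_N^*=\chi_1(\vartheta)\Phi_N$. Proposition \ref{prop:coercive} and Markov's inequality give $\|\Phi_N-f\Psi_N^*\|^2\le CR^{-2}+o(1)$. Fix $R\ge1$ so large that this norm is at most $1/4$, and that $B:=\{\vartheta\le4\}$ has $\QQ_N$-probability at least $1/2$.

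We have $|\nabla\vartheta|^2\le N$ and $\cH\ge-C$. So (\ref{ims}) shows that $\la f\Psi_N^*,\cH f\Psi_N^*\ra\le C$. On $B$, the error (\ref{err}) is bounded if $s$ is large. Then (\ref{barta}) with ${\bf v}=\nabla S$ gives
$$\int|\nabla f|^2d\QQ_N\le CN .$$
The function $f$ is supported in $B$, where $\QQ_N$ and $\GG_N$ are comparable by Lemma \ref{lem:prob}(iii). We apply (\ref{bessel}) in the variables $y_i=\zeta(x_i)$ and obtain
$$\|(f-p_nf){\bf 1}_B\|^2_{L^2(\QQ_N)}\le C/n .$$
Fix $n$ so that the right-hand side is at most $1/16$.

A symmetric polynomial of degree $\le n$ is a polynomial in the first $n$ power sums. Choose $f^j\in C_c^\infty$ equal to $\zeta^j$ on $[a-1,b+1]$. On $B$ we may then write $p_nf=P_N(\la f^1,Y\ra,\dots,\la f^n,Y\ra)$, with $\deg P_N\le n$. The functions $\zeta^j$ are linearly independent modulo constants, so by (\ref{clt}) the arguments converge to a non-degenerate Gaussian vector.

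The coefficients of $P_N$ are bounded. Otherwise, after normalizing, we would obtain a nonzero polynomial vanishing at this Gaussian vector with probability at least $1/2$. So $P_N\to P$ along a subsequence. The functional
$$\Theta(Y):=\chi_1(|Y|_m/2R)\,P(\la f^1,Y\ra,\dots,\la f^n,Y\ra)$$
is regular. Its cutoff equals $1$ on the support of $f$ and vanishes on $A_N\setminus B$. Since $\QQ_N(A_N)\to1$, we get $\|f-\Theta(Y)\|_{L^2(\QQ_N)}\le1/4+o(1)$. Hence $\|\Phi_N-\Theta(Y)\Psi_N^*\|\le1/2+o(1)$, which contradicts (\ref{orth}).

\medskip\noindent{\bf C. Conclusion.} By (\ref{quasi}) and the min-max principle, $\limsup(E_j-E_*)/N\le\lambda_j$.

Suppose that $(E_j-E_*)/N<\lambda_j-\delta$ along a subsequence, with $\delta>0$. The spectral subspace of $\cH$ for $(-\infty,\lambda_j-\delta]$ then has dimension greater than $j$. It contains a real unit vector $\Phi_N$ orthogonal to $\iota_N\Pi_0,\dots,\iota_N\Pi_{j-1}$. For $l\ge j$,
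$$|\la\Phi_N,\iota_N\Pi_l\ra|\le\delta^{-1}\|(\cH-\lambda_l)\iota_N\Pi_l\|\to0 .$$
This contradicts {\bf B}. So $(E_j-E_*)/N\to\lambda_j$, which proves Theorem \ref{th:spectrum}.

In particular, the spectrum of $\cH$ below $\lambda_1/2$ is a single simple eigenvalue. By (\ref{quasi}), $\|\cH\iota_N1\|\le C/N$. Hence this eigenvalue is $O(1/N)$, and so is the component of $\iota_N1$ orthogonal to $\Psi_N$. Finally $\|\iota_N1-\Psi_N^*\|^2\le e^{-N^c}$. The total variation bound follows by Cauchy--Schwarz, and Theorem \ref{th:ground} is proved. \hfill$\Box$

\subsection{The space-time covariance kernel}

For real $f\in C_b^\infty$ and ${\rm Im}\,t\le0$, let $\mathcal W(f):=e^{\II(\la f,Y\ra-{\sf m}(f))}$ and $\mathcal U(t):=e^{-\II t(H-E_0)/N}$. Define
$$C_t(f,h):=\frac1{2\beta}\,\Lambda\hat f\cdot\Omega^{-1}e^{-\II\beta\omega t\Omega}\Lambda\hat h .$$

\begin{Theorem}[free field limit]\label{th:cov}
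Let $f^1,\dots,f^n\in C_b^\infty$ be real, and let ${\rm Im}(t_j-t_{j+1})\le0$ for all $j$. Then
$$\la\Psi_N,\mathcal W(f^1)\,\mathcal U(t_1-t_2)\,\mathcal W(f^2)\cdots\mathcal U(t_{n-1}-t_n)\,\mathcal W(f^n)\Psi_N\ra$$
converges to $\exp\big(-\frac12\sum_jC_0(f^j,f^j)-\sum_{j<l}C_{t_j-t_l}(f^j,f^l)\big)$.
\end{Theorem}

\noindent{\bf Remark.} For $U=0$ we have $C_t(f,h)=\frac1{2\beta}\sum_kkf_kh_ke^{-\II\beta\omega kt}$. For $t=-\II\tau$, this is the integral of $f'(x_1)h'(x_2)$ against
$$\frac1{\pi^2\beta}\log\left|\frac{\sin\frac12(\theta_1+\theta_2+\II\beta\omega\tau)}{\sin\frac12(\theta_1-\theta_2+\II\beta\omega\tau)}\right|,\qquad\theta_j=\theta(x_j).$$
This is a multiple of the Dirichlet Green function of the strip $0<\theta<\pi$. It is the prediction of \cite{DSVC,BD}, with Luttinger parameter $2/\beta$.

\begin{proof}
By Theorem \ref{th:ground} we may replace $\Psi_N$ by $\iota_N1$. By (\ref{quasi}) and $|E_0-E_*|\le C$,
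$$\|\mathcal U(t)\iota_N\Pi-\iota_Ne^{-\II t\cH_\infty}\Pi\|\to0 .$$
By (\ref{mult}), $\mathcal W(f)\iota_N\Pi$ is close to $\iota_N\Pi'$ whenever $\Pi'$ is close to $e^{\II\sum\alpha_j(f)z_j}\Pi$ in $\mathcal F$. All these operators are contractions. Applying them one at a time shows that the limit is the corresponding expression in $\mathcal F$.

For imaginary times, that expression is a characteristic function of independent stationary Ornstein--Uhlenbeck processes with rates $\eps_j$. The formula follows, since $C_t(f,h)=\sum_j\alpha_j(f)\alpha_j(h)e^{-\II\eps_jt}$. It extends to the other times by analytic continuation and continuity.
\end{proof}

\subsection{Local statistics}

\begin{Theorem}[universality]\label{th:local}
Under the Assumptions, let $(x_i)$ have law $\Psi_N^2dx$.
\begin{itemize}
\item[(i)] For every $x_0\in(a,b)$, the points $2\pi N\rho(x_0)(x_i-x_0)$ converge in law to {\rm Sine}$_\beta$.
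\item[(ii)] For every $n$, the $n$ largest of the points $|q'(b)|^{1/3}N^{2/3}(x_i-b)$ converge in law to the $n$ largest points of {\rm Airy}$_\beta$.
\end{itemize}
\end{Theorem}

\begin{proof}
By Theorem \ref{th:ground} it suffices to work under $\QQ_N$. Let $\mathcal P_N$ be either rescaled object, and $\mathcal P$ its claimed limit. We have $\rho=(\rho_{sc}\circ\zeta)\zeta'$, and hence $2\zeta'(b)=|q'(b)|^{1/3}$. So (F3) says that $\mathcal P_N\to\mathcal P$ under $\GG_N$.

We first show that, under $\GG_N$, $\mathcal P_N$ is asymptotically independent of $(Y_1,\dots,Y_r)$. We work in the variable $y=\zeta(x)$. Let $\psi\in C_c^\infty$ and $\tau(y):=y+\psi(y)/N$. Let $\mathcal J_N$ be the density, with respect to $\GG$, of the law of $(\tau^{-1}(y_i))$. Then
$$\log\mathcal J_N=g\la\log(1+D\psi/N),X^{\otimes2}\ra+(1-g)\la\log\tau',X\ra-\beta\la2y\psi+\psi^2/N,X\ra .$$
Expand in $1/N$. The terms of order $N$ cancel by (\ref{sym}), leaving
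$$\log\mathcal J_N=-\beta\la2y\psi-(D\psi)\rho_{sc},Y\ra+c_\psi+O\big((1+|Y|_m)^2/N\big).$$
On $[-1,1]$, the function $2y\psi-(D\psi)\rho_{sc}$ equals ${\rm p.v.}\int\frac{\psi(s)\rho_{sc}(s)}{y-s}ds$. By (\ref{cheb}) it can be any smooth function, up to a constant. Given $t\in\R^r$, we can therefore choose $\psi$ so that $\log\mathcal J_N=\sum_kt_kY_k+c_\psi+o(1)$ in probability.

The map $\tau^{-1}$ changes $|Y|_m$ by $O(1)$. So $\mathcal J_N$ is tight under $\mathcal J_Nd\GG$, which means that it is uniformly integrable under $\GG$. The map $\tau^{-1}$ does not change the limit law of $\mathcal P_N$: it is negligible at the edge, and asymptotically a translation in the bulk. Thus every subsequential limit $(\mathcal P,\Upsilon)$ of $(\mathcal P_N,(Y_1,\dots,Y_r))$ satisfies
$$\EE\big[\mathcal O(\mathcal P)\,e^{t\cdot\Upsilon+c_\psi}\big]=\EE\,\mathcal O(\mathcal P)$$
for all $t$ and all bounded continuous $\mathcal O$. Taking $\mathcal O=1$ identifies $c_\psi$. Independence follows from the uniqueness of Laplace transforms.

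By Lemma \ref{lem:prob}(ii), $\mathcal O(\mathcal P_N)$ is then asymptotically uncorrelated with every regular $\Theta(Y)$. Take $\Theta=\chi_1(|Y|_m/R)e^{T(Y)}$. Lemma \ref{lem:prob}(iii) gives
$$\EE_{\QQ_N}\Big[\big(\mathcal O(\mathcal P_N)-\EE\,\mathcal O(\mathcal P)\big)\chi_1(|Y|_m/R)\Big]\to0 .$$
Let $R\to\infty$ and use Lemma \ref{lem:prob}(i).
\end{proof}

\section{Appendix. Transforms and elementary estimates}

\subsection{Stieltjes transforms}

For compactly supported H\"older functions $\sigma_1,\sigma_2$ and $f\in C^1$,
\begin{equation}\label{sym}
\la Df,\sigma_1\otimes\sigma_2\ra=\int f\,\big[(L\sigma_1)'\sigma_2+(L\sigma_2)'\sigma_1\big].
\end{equation}
Let $\sigma$ be such a function, or a Poisson integral as in \S\ref{macro}. Its Stieltjes transform has boundary value $(L\sigma)'-\II\pi\sigma$. The cube of this function has integral $0$ by Cauchy's theorem. Taking the imaginary part gives
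\begin{equation}\label{cubic}
\int\big((L\sigma)'\big)^2\sigma=\frac{\pi^2}3\int\sigma^3 .
\end{equation}
We also use two classical formulas:
\begin{equation}\label{cheb}
\int_{-1}^1\frac{\sin(k\arccos s)}{z-s}\,ds=\pi\big(z-\sqrt{z^2-1}\big)^k,
\end{equation}
\begin{equation}\label{logcos}
\log|\cos\theta_1-\cos\theta_2|=-\log2-\sum_{k\ge1}\frac2k\cos k\theta_1\cos k\theta_2 .
\end{equation}
For $z\in[-1,1]$, the principal value in (\ref{cheb}) is $\pi\cos(k\arccos z)$.

\subsection{Norms of the fluctuation field}\label{app:norms}

Let ${\rm Ext}$ be Seeley's linear extension operator \cite{See}. It maps functions on $I$ to functions supported in a fixed compact subset of $(a-1,b+1)$, and it is bounded for every $C^j$ norm. Put $e_k:={\rm Ext}(\cos k\theta)$. Since $\cos k\theta$ is a Chebyshev polynomial in $\xi$, Markov's inequality for polynomials gives $\|e_k\|_{C^j}\le C_jk^{2j}$.

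\begin{Lemma}\label{lem:norms}
Let $s\ge1$.
\begin{itemize}
\item[(i)] If $f$ vanishes on $I$, then $|\la f,Y\ra|\le\|f\|_{C^s}\dd_s$.
\item[(ii)] If $R$ vanishes on $I^2$, then $|\la R,Y^{\otimes2}\ra|\le C\|R\|_{C^{s+1}}|Y|_1\dd_s$.
\item[(iii)] If $m\ge2s+2$ and $\|f\|_{C^m}\le1$, then $|f_k|\le Ck^{-m}$ and $|\la f,Y\ra-\sum_{k\ge1}f_kY_k|\le C\dd_s$.
\end{itemize}
\end{Lemma}

\begin{proof}
Statement (i) is Taylor's formula. For (ii), let $R_1$ be obtained from $R$ by applying ${\rm Ext}$ in the variable $x$. Then $R_1$ vanishes for $y\in I$, and $R-R_1$ vanishes for $x\in I$. In each case, integrate the other variable first, at the cost of a factor $|Y|_1$, and apply (i).

For (iii), $f$ is an even, periodic $C^m$ function of $\theta$, which gives the bound on $f_k$. Now apply (i) to $f-f_0-\sum_{k\ge1}f_ke_k$.
\end{proof}

\subsection{The frequency matrix}

\begin{Lemma}\label{lem:root}
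The matrix $\Sigma=\Omega-\Lambda$ is positive semi-definite, and $\Lambda^j\Sigma\Lambda^j$ is bounded for every $j$. The operator $\Omega^{-1}$ acts continuously on the space of rapidly decreasing sequences. This space contains the eigenvectors $w_j$, and expansions in the basis $(w_j)$ converge in it.
\end{Lemma}

\begin{proof}
The matrix $B:=\Lambda\hat U\Lambda/2\omega$ is positive semi-definite and rapidly decreasing. Let $R_0=(\Lambda^2+t^2)^{-1}$ and $R=(\Lambda^2+B+t^2)^{-1}$, so that $0\le R\le R_0\le(1+t^2)^{-1}$. Then
$$\Sigma=\frac2\pi\int_0^\infty t^2(R_0-R)\,dt=\frac2\pi\int_0^\infty t^2R_0(B-BRB)R_0\,dt .$$
The first formula gives positivity. The second gives the bounds, because $R_0$ commutes with $\Lambda$.

The identity $\Omega^{-1}=\Lambda^{-1}-\Lambda^{-1}\Sigma\Omega^{-1}$ gives the continuity of $\Omega^{-1}$. The identity $\Lambda w_j=\Omega_jw_j-\Sigma w_j$ shows by induction that $w_j$ is rapidly decreasing. Finally $\Omega^r-\Lambda^r$ is bounded for every integer $r\geq 1$. So the norms $\|\Omega^r\cdot\|$ and $\|\Lambda^r\cdot\|$ are equivalent, which gives the convergence of the expansions.
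\end{proof}

\end{document}
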